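# Superdiffusivity of SDEs with singular incompressible drift and a phase transition in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Brownian motion driven by an isotropic, divergence-free, self-similar Gaussian drift of regularity just below $H-1$, where $H\in(0,1)$. Renormalization group arguments from the 1980s predict a displacement of order $t^{1/(2-H)}$, and this has been proved for small $H$. We prove the predicted lower bound on the mean square of the maximal displacement for every $H$ and in every dimension $d\ge2$. In the plane we prove the prediction up to constants for all $H<1/2$, and we show that it is false for $H>2/3$.

**Contents**

1. Introduction
2. The Gaussian drift and the environment process
3. The lower bound in any dimension
4. A Poincaré inequality for the generator equation
5. Rigidity of first integrals
6. The planar diffusion and its properties

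## 1. Introduction

This paper is about the long-time behaviour of the stochastic differential equation
$$dX_t=V(X_t)\,dt+\sqrt2\,dB_t,\qquad X_0=0,\tag{1.1}$$
in $\mathbb R^d$, $d\ge2$. Here $B$ is a Brownian motion and $V_i=\sum_j\partial_j\psi^{ij}$, where $\psi$ is an antisymmetric matrix whose entries above the diagonal are independent fractional Brownian fields with Hurst exponent $H\in(0,1)$. The drift is stationary and divergence-free. Locally it is a distribution of any Hölder regularity $\beta<H-1$, so these examples sweep out the whole range $\beta\in(-1,0)$.

Equations with distributional drift were solved for $\beta>-1/2$ in [FIR]. The range $\beta>-2/3$ was reached, for drifts that can be enhanced, by Delarue and Diel [DD] on the line and by Cannizzaro and Chouk [CC] in any dimension. For divergence-free drifts one can go further [O, GP].

For $\beta>-1$ the drift is a perturbation of the Laplacian on small scales. On large scales the roles are reversed. The part of $V$ at scale $r$ has size $r^{H-1}$, so it moves the particle a distance $r$ in time $r^{2-H}\ll r^2$. This suggests
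$$|X_t|\approx t^{\zeta},\qquad \zeta=\frac1{2-H}.\tag{1.2}$$
The renormalization group predicts that this exponent is exact; see [BCGL] and the review [BG].

Komorowski and Olla [KO] proved superdiffusivity, with upper and lower exponents that do not match. The borderline case $H=0$, where the enhancement is logarithmic, is now well understood [TV, CHT, CMOW, ABK1]. For $H>0$, Armstrong, Bou-Rabee and Kuusi [ABK2] proved (1.2) in every dimension, in a precise quenched form, provided that $H$ is sufficiently small. Their method compares the generator with a Laplacian at each scale, and this requires a small parameter. The same is true of their work on gradient drifts [ABK3]. To our knowledge, (1.2) has not been proved outside this perturbative regime.

To keep (1.1) classical we remove from $\psi$ the scales below some $\varepsilon\in(0,1]$, as described in Section 2. **All constants are independent of $\varepsilon$**, so the results cover both smooth drifts and the distributional limit (Remark 2.2). We write $\mathbb P$ and $\mathbb E$ for the joint law of $V$ and $B$, and
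$$S_t=\sup_{t'\le t}|X_{t'}|.$$
The first result has no restriction on $d$ or $H$.

**Theorem 1.1.** *Let $d\ge2$, $H\in(0,1)$ and $p>2-H$. There is $c>0$ such that*
$$\mathbb E[S_t^p]\ge c\,t^{p\zeta}\qquad\text{for all }t\ge1.$$
*In particular, $\limsup_{t\to\infty}t^{-2\zeta}\,\mathbb E|X_t|^2>0$.*

The main result confirms (1.2) in the plane throughout the rough regime, where the regularity of the drift is below $-1/2$.

**Theorem 1.2.** *Let $d=2$ and $H\in(0,\frac12)$. There are $c,C>0$ such that, for all $t\ge1$ and $\delta\in(0,1)$,*
$$c\,t^{2\zeta}\le\mathbb E\big[\operatorname{Var}(X_t\mid V)\big]\le\mathbb E|X_t|^2\le\mathbb E[S_t^2]\le C\,t^{2\zeta},\qquad \mathbb P(S_t\le\delta t^{\zeta})\le C\delta^{1/3}.$$

Thus $t^\zeta$ is the typical size of $S_t$. It is also, in mean square, the distance between two independent particles in the same environment.

Some restriction on $H$ is necessary. Note that $\frac1{2H}<\zeta$ exactly when $H>\frac23$.

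**Theorem 1.3.** *Let $d=2$ and $H\in(\frac23,1)$. There are $c,C,\delta>0$ such that, for all $M,t\ge1$,*
$$\mathbb P\big(S_t\ge Mt^{1/(2H)}\big)\le CM^{-c},\qquad\mathbb E[S_t^2]\ge c\,t^{2\zeta+\delta}.$$
*Moreover, $\limsup_{t\to\infty}t^{-2\zeta-\delta}\,\mathbb E|X_t|^2>0$.*

So for $H>2/3$ the prediction fails in both directions. A typical particle is polynomially slower than (1.2), while rare fast particles make the mean square displacement polynomially larger. We do not settle the range $\frac12\le H\le\frac23$ in the plane, nor the upper bound for $d\ge3$.

Theorem 1.1 follows from a sum rule. Adding a constant to the drift changes the mean displacement by a known amount, and the particle cannot distinguish this constant from a local Cameron–Martin shift. Perturbation arguments of this kind are familiar from the KPZ equation [BQS]. Theorem 1.3 combines the sum rule with trapping by closed streamlines, an effect well known in physics [I].

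Theorem 1.2 rests on a Poincaré inequality for the generator with the anomalous factor $r^{2-H}$ in place of $r^2$. We prove it by induction on the scale, closing the induction by compactness. If the inequality failed, rescaling would produce a nonconstant function, of Sobolev regularity almost $1-H/2$, which is transported by $V$ without dissipation. Such a function would be constant along the contour lines of $\psi$. We show that for $H<1/2$ these lines are too sparse to carry so regular a function.

Several ingredients have precedents. The compactness scheme is in the spirit of [AL]. The link between enhanced diffusion and the absence of regular invariant functions goes back to [CKRZ]. Our energy is a version of the variational functional of [FP]. Lemma 5.1 is related to [Z], Lemma 5.3 uses sprinkling as in [BT], and Lemma 5.4 is modelled on the restriction theorems of [KK, ABMP].

**Plan of the paper.** Section 2 defines the drift and collects standard tools. Theorem 1.1 is proved in Section 3. Section 4 derives the Poincaré inequality from a rigidity statement, whose proof occupies Section 5. Section 6 contains the proofs of Theorems 1.2 and 1.3.

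**Notation.** $B_r$ is the ball of radius $r$ centred at $0$, and $Q(z,r)$ is the closed square of side $2r$ centred at $z$. Rectangles are axis-parallel, and dyadic numbers are integer powers of $2$. We write $\|\cdot\|_p$ for the norm of $L^p(\mathbb P)$ and $E_x$ for expectation in a fixed environment with starting point $x$. The fractional Sobolev space is $W^{s,2}$, with Gagliardo seminorm $[\,\cdot\,]$. The constants $c,C$ may change from line to line. They depend on $d$, $H$, the kernel $k$ below and any fixed exponents.

## 2. The Gaussian drift and the environment process

Fix a nonzero smooth radial function $k\ge0$ supported in $B_1$. Let $\xi$ be a white noise on $\mathbb R^d\times(0,\infty)$ with intensity $\sigma^{-1-d}\,dy\,d\sigma$, and set
$$\psi_{r,R}(x)=\int_{r<\sigma\le R}\sigma^Hk\Big(\frac{x-y}\sigma\Big)\,\xi(dy,d\sigma).$$
This is $0$ if $r\ge R$. For $R=\infty$ only the increments are defined. By isotropy and scaling, $\psi_{0,\infty}$ is a multiple of the fractional Brownian field. Taking independent copies $\psi^{ij}=-\psi^{ji}$, $i<j$, built from noises $\xi^{ij}$, we define
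$$V_i=\sum_j\partial_j\psi^{ij}_{\varepsilon,\infty}.$$
In the plane, $V=\nabla^\perp\psi_{\varepsilon,\infty}$ with $\nabla^\perp=(\partial_2,-\partial_1)$. The generator of (1.1) is $\mathscr G=\Delta+V\cdot\nabla$.

We use the following standard properties. The second comes from Dudley's bound and Gaussian concentration.

* **(P1)** Disjoint ranges of scales give independent fields. The field $\psi_{r,R}$ is invariant in law under isometries, has range of dependence $2R$, and is smooth if $r>0$. The field $\psi_{\lambda r,\lambda R}(\lambda\,\cdot)$ has the law of $\lambda^H\psi_{r,R}$. Almost surely, $\psi_{r,1}\to\psi_{0,1}$ in $C^{H'}_{\rm loc}$ as $r\to0$, for every $H'<H$.
* **(P2)** For fixed $A$, the variables $R^{-H}\sup_{B_{AR}}|\psi_{r,R}|$ and $r^{1-H}\sup_{B_{Ar}}|\nabla\psi_{r,R}|$ have Gaussian tails, uniformly in $r$ and $R$. The same holds if $\xi$ is restricted to a measurable set.

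The drift is smooth and grows at most logarithmically, so (1.1) has a global solution. Since $\operatorname{div}V=0$, Lebesgue measure is invariant. Hence the environment seen from the particle is stationary under $\mathbb P$, and its time reversal is the corresponding process for $-V$; see [KLO]. In particular, $X$ has stationary increments, and $G(X_t)$ has the law of $G(0)$ for every stationary field $G$ built from the noise.

**Lemma 2.1.** *Let $p\ge2$ and let $G$ be a smooth stationary vector field. Then*
$$\Big\|\sup_{t'\le t}\Big|\int_0^{t'}\operatorname{div}G(X_\tau)\,d\tau\Big|\Big\|_p\le C\sqrt t\,\|G(0)\|_p.\tag{2.1}$$
*Moreover, $\|S_t\|_p\le C(\sqrt t+t)$, and for integers $n\ge0$,*
$$\|S_{2^n}\|_2\le C2^{n/2}+\sum_{j=0}^n2^{(n-j)/2}\|X_{2^j}\|_2.\tag{2.2}$$

*Proof.* The first bound is the forward–backward martingale estimate; compare [KLO, Lemma 2.4]. The backward and forward Itô integrals of $G(X)$ against $X$ differ by $2\int\operatorname{div}G(X)\,d\tau$. Their drift parts cancel, because the reversed process has drift $-V$. The Burkholder–Davis–Gundy inequality then gives (2.1).

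For the second bound, apply (2.1) to the scales of $V$ below $1$ and use (P2) for the others. For (2.2), split a time interval into dyadic pieces, and bound the largest increment at each level by the $\ell^2$-norm of all increments at that level. ∎

**Remark 2.2.** By Lemma 2.1 the laws of $X$ are tight as $\varepsilon\to0$, and all moments of $S_t$ stay bounded. So the statements of Theorems 1.1–1.3 about the law of $X$ under $\mathbb P$ also hold for every limit point, that is, for the equation with distributional drift.

## 3. The lower bound in any dimension

*Proof of Theorem 1.1.* For $R\ge1$ put
$$h_R(y,\sigma)=c_kR^{-H}y_2\,\mathbf 1_{\{|y|\le3R,\ R<\sigma\le2R\}},\qquad Z_R=\xi^{12}(h_R).$$
Then $Z_R$ is a centred Gaussian variable with variance $CR^{2-2H}$. Shifting $\xi^{12}$ by $h_R$ adds a smooth function to $\psi^{12}$. Since $k$ is radial, we can choose the constant $c_k$ so that this function equals $x_2$ on $B_R$. The shift therefore adds to $V$ a field $F_R$ which is bounded uniformly in $R$ and equals $e_1$ on $B_R$.

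The law of the solution with drift $V+\theta F_R$ can be computed either by the Cameron–Martin theorem or by Girsanov's theorem. Differentiating both formulas at $\theta=0$ gives
$$\mathbb E[Y Z_R]=\frac1{\sqrt2}\,\mathbb E\Big[Y\int_0^tF_R(X_\tau)\cdot dB_\tau\Big]\tag{3.1}$$
for every square integrable functional $Y$ of the path on $[0,t]$. We draw two conclusions.

First, $F_R=F_{2R}$ along paths with $S_t<R$, so
$$\mathbb E\big[X^1_t\,\mathbf 1_{\{S_t<R\}}(Z_{2R}-Z_R)\big]=0.$$
Second, $\mathbb E[X_t^1Z_R]\to2^{-1/2}\,\mathbb E[X^1_tB^1_t]$ as $R\to\infty$. By Girsanov's theorem, this limit is the derivative at $\theta=0$ of the mean of $X_t^1$ for the drift $V+\theta e_1$. That drift is also stationary and divergence-free, so the mean is exactly $\theta t$, and the limit is $t$.

With $R_j=2^jR_0$ and any $R_0\ge1$, we obtain the sum rule
$$t=\mathbb E[X^1_tZ_{R_0}]+\sum_{j\ge0}\mathbb E\big[X^1_t\,\mathbf 1_{\{S_t\ge R_j\}}(Z_{R_{j+1}}-Z_{R_j})\big].\tag{3.2}$$
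Take $R_0=\max(1,\|S_t\|_p)$ and $1<q<p/(2-H)$. Then $\|S_t\mathbf 1_{\{S_t\ge R_j\}}\|_q\le R_j2^{-jp/q}$. Hölder's inequality in (3.2) yields
$$t\le CR_0^{2-H}\Big(1+\sum_{j\ge0}2^{j(2-H-p/q)}\Big)\le CR_0^{2-H}.$$
This proves the bound for large $t$. For the remaining $t\ge1$, the identity $\mathbb E[X_1^1B_1^1]=\sqrt2$ gives $\|S_t\|_p\ge c$. The last assertion follows from the case $p=2$ and (2.2), since $\zeta>1/2$. ∎

## 4. A Poincaré inequality for the generator equation

From now on $d=2$. In this section $H<1/2$.

**Definition 4.1.** Let $\psi$ be smooth. A *triple* for $\psi$ consists of smooth functions $u,f$ and a smooth vector field $g$ such that
$$\nabla^\perp\psi\cdot\nabla u=\operatorname{div}g+f.$$
Its *energy at scale $r$* in a set $U$ is
$$\mathcal E_r(U)=\int_U\big(|\nabla u|^2+|g|^2+r^{2-H}f^2\big).$$

A solution of the generator equation $\mathscr Gu=f$ gives the triple $(u,-\nabla u,f)$ for $\psi_{\varepsilon,\infty}$.

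**Theorem 4.2.** *For every $r>0$ there is a random variable $\mathcal K_r$, with $\mathbb E\mathcal K_r^q\le C_q$ for all $q\ge1$, such that every triple for $\psi_{\varepsilon,\infty}$ satisfies*
$$\sup_{|h|\le r}\int_{B_r}|u(x+h)-u(x)|^2\,dx\le\mathcal K_r\,r^{2-H}\,\mathcal E_r(B_{30r}).$$

The proof depends on the following statement, which is proved in Section 5.

**Proposition 4.3.** *There is $s\in(\frac12,1-\frac H2)$ with the following property. Let $\phi$ be a deterministic Lipschitz function and $\psi=\psi_{0,1}+\phi$. Almost surely, the following holds on every open rectangle $U$. Suppose that $\psi_n$ are smooth, that $\psi_n\to\psi$ in $C^{H'}(U)$ for all $H'<H$, and that $(u_n,g_n,f_n)$ are triples for $\psi_n$ with*
$$u_n\to u\ \text{ in }W^{s,2}(U),\qquad\int_U\big(|g_n|^2+f_n^2+|g_n|\,|\nabla u_n|\big)\to0.\tag{4.1}$$
*Then $u$ is constant.*

The term $|g_n||\nabla u_n|$ in (4.1) expresses the absence of dissipation.

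### 4.1. Crossing constants

An *$r$-brick* is a closed rectangle $R$ with sides $3r$ and $r$. We write $R^+$ for its $r$-neighbourhood in the maximum norm. It is a *grid brick* if $r$ is dyadic and its vertices lie in $r\mathbb Z^2$. A *crossing* is a curve in $R$ joining the two short sides.

Let $\kappa(R,\psi)$ be the smallest $K$ such that every triple for $\psi$ on $R^+$ satisfies
$$\inf_{\text{crossings }\gamma}\big(\operatorname{osc}_\gamma u\big)^2\le Kr^{-H}\mathcal E_r(R^+).$$
It depends only on $\nabla\psi$ in $R^+$. It is lower semicontinuous in $\psi\in C^1$, and hence measurable. Averaging over straight crossings gives
$$\kappa(R,\psi)\le3r^H.\tag{4.2}$$
Our goal is a bound that does not grow with $r$. We first show that crossing constants control increments.

**Lemma 4.4.** *Let $\rho$ be dyadic and $\eta\in(0,1)$. Let $U$ be a rectangle and $U'$ its $10\rho$-neighbourhood in the maximum norm. Put*
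$$\mathcal K=\sup_{j\ge0}\,2^{-j\eta}\max\{\kappa(R,\psi):R\text{ a grid }2^{-j}\rho\text{-brick with }R^+\subset U'\}.$$
*Then, for every triple and every $|h|\le\rho$,*
$$\int_U|u(x+h)-u(x)|^2\,dx\le C\mathcal K\rho^{\eta}|h|^{2-H-\eta}\,\mathcal E_\rho(U').$$

*Proof.* In each grid brick choose a crossing on which the oscillation of $u$ is at most twice the bound given by $\kappa$. Let $S$ be a dyadic square of side $\rho_j=2^{-j}\rho$. Let $\Sigma(S)$ be the union of the chosen crossings of the six grid $\rho_j$-bricks containing $S$. Horizontal and vertical crossings meet in $S$, so $\Sigma(S)$ is connected. The oscillation of $u$ on it is at most
$$a(S)=2\sum_{R\supset S}\big(\kappa(R,\psi)\,\rho_j^{-H}\,\mathcal E_\rho(R^+)\big)^{1/2}.$$

If $S$ and $S'$ share a side, they lie in a common brick, so $\Sigma(S)$ meets $\Sigma(S')$. The same is true if $S'$ is a child of $S$, because one of the vertical bricks containing $S'$ spans the height of $S$.

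Let $S_j(x)$ be the square of side $\rho_j$ containing $x$. By continuity of $u$, the value $u(x)$ differs from any value of $u$ on $\Sigma(S_i(x))$ by at most $\sum_{j\ge i}a(S_j(x))$. Since the sets $R^+$ have bounded overlap at each scale,
$$\int a(S_j(x))^2\,dx\le C\mathcal K\,2^{j\eta}\rho_j^{2-H}\,\mathcal E_\rho(U'),$$
where the integral runs over the $2\rho$-neighbourhood of $U$. Choose $i$ with $\rho_{i+1}<|h|\le\rho_i$. The squares $S_i(x)$ and $S_i(x+h)$ are joined by a chain of at most three adjacent squares. Summing the $L^2$-norms over $j\ge i$ proves the lemma. ∎

Next we turn a bound that holds with high probability into a moment bound. For an $r$-brick $R$, define
$$p(r,K,L)=\sup_\phi\,\mathbb P\big(\kappa(R,\psi_{\varepsilon,r}+\phi)>K\big),$$
where $\phi$ runs over deterministic smooth functions with $|\nabla\phi|\le Lr^{H-1}$ on $R^+$. This does not depend on the position of $R$.

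**Lemma 4.5.** *There are $\eta_0,L_0>0$ with the following property. Call a dyadic scale $r$* $K$-good *if $p(r,K,L_0)\le\eta_0$. Suppose that all dyadic scales up to and including $r$ are $K$-good. Then*
$$\mathbb E\,\kappa(R,\psi_{\varepsilon,\bar r}+\phi)^q\le C_qK^q$$
*for every $r$-brick $R$, every $\bar r\in[r,\infty]$, every $q\ge1$ and every smooth $\phi$ with $|\nabla\phi|\le L_0r^{H-1}$ on $R^+$.*

*Proof.* We claim that, for some $C_0\ge1$,
$$p(16r,C_0K,2L)\le C_0\,p(r,K,L)^2+C_0e^{-cL^2}.\tag{4.3}$$
Consider the brick $[0,48r]\times[0,16r]$ and its two strips at heights $[2r,3r]$ and $[13r,14r]$. Cover each strip by overlapping horizontal $r$-bricks, and link consecutive ones by vertical $r$-bricks centred on the strip. If all the bricks of one strip have $\kappa\le K$, gluing their crossings shows that the large brick has $\kappa\le C_0K$.

Now condition on $\psi_{r\vee\varepsilon,16r}$. Since $H<1/2$, we have $2L(16r)^{H-1}\le\frac12Lr^{H-1}$. So by (P2), outside an event of probability $Ce^{-cL^2}$, the gradient of $\phi+\psi_{r\vee\varepsilon,16r}$ is at most $Lr^{H-1}$ on the enlarged large brick. Each strip then fails with conditional probability at most $Cp(r,K,L)$, and the two strips are conditionally independent by (P1). This proves (4.3).

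Take $\eta_0=(2eC_0)^{-1}$ and $L_0$ large. Iterating (4.3) from the good scale $16^{-n}r$ gives
$$p(r,C_0^nK,2^nL_0)\le(2C_0)^{-1}e^{-2^n}\qquad\text{for all }n\ge0.$$
Conditioning on $\psi_{r\vee\varepsilon,\bar r}$ and using (P2) again, we find
$$\mathbb P\big(\kappa(R,\psi_{\varepsilon,\bar r}+\phi)>C_0^nK\big)\le Ce^{-2^n},$$
which implies the moment bounds. ∎

There are $O(4^j)$ bricks of generation $j$ in Lemma 4.4. So if the relevant scales are $K$-good and $U$ has diameter $O(\rho)$, summing the $q$-th moments with $q>2/\eta$ gives
$$\mathbb E\mathcal K^q\le C_qK^q.\tag{4.4}$$

### 4.2. Closing the induction

**Proposition 4.6.** *There is $K<\infty$ such that, for every $\varepsilon\in(0,1]$, every dyadic scale is $K$-good.*

*Proof.* Suppose not. Then there are $K_n\to\infty$ and $\varepsilon_n$ for which some dyadic scale is not $K_n$-good. By (4.2) there is a smallest such scale $r_n$, and $\nu_n:=r_n^{-H}\le3/K_n\to0$.

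Let $R=[0,3]\times[0,1]$. Choose $\phi_n$, admissible in the definition of $p(r_n,K_n,L_0)$, such that the brick $r_nR$ has $\kappa>K_n$ with probability greater than $\eta_0$.

Rescale space by $r_n$ and the stream function by $r_n^{-H}$. By (P1), we can realize all the rescaled fields on one probability space as
$$\psi_n=\psi_{\varepsilon_n/r_n,1}+\tilde\phi_n,\qquad|\nabla\tilde\phi_n|\le L_0\ \text{ on }R^+.$$
We may subtract constants and pass to a subsequence, so that $\tilde\phi_n$ converges uniformly on $R^+$ to a Lipschitz function $\phi$. Then almost surely $\psi_n\to\psi_{0,1}+\phi$ in $C^{H'}(R^+)$ for all $H'<H$.

A triple $(u,g,f)$ for the original field becomes the triple $(u,\,r_n^{1-H}g,\,r_n^{2-H}f)(r_n\,\cdot)$ for $\psi_n$. In terms of the rescaled triple, the quantity $r_n^{-H}\mathcal E_{r_n}(r_nR^+)$ equals
$$e_n=\int_{R^+}\big(\nu_n|\nabla u|^2+\nu_n^{-1}|g|^2+f^2\big).$$

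Let $s$ be as in Proposition 4.3, and fix $\eta>0$ with $2s<2-H-\eta$. Apply Lemma 4.4 with $\rho=2^{-6}r_n$ and $U$ the $\frac12r_n$-neighbourhood of $r_nR$. Only scales below $r_n$ are involved, and these are $K_n$-good. By (4.4), there is $M$ independent of $n$ such that, with probability at least $1-\eta_0/2$, every rescaled triple satisfies
$$\int_{U/r_n}|u(x+h)-u(x)|^2\,dx\le M|h|^{2-H-\eta}K_ne_n\qquad\text{for }|h|\le2^{-6}.\tag{4.5}$$

Hence, with probability at least $\eta_0/2$, there are infinitely many $n$ for which both (4.5) and $\kappa>K_n$ hold. Fix such an outcome at which the conclusion of Proposition 4.3 also holds. For these $n$ there are triples $(u_n,g_n,f_n)$ with $K_ne_n=1$ and
$$\operatorname{osc}_\gamma u_n>1\qquad\text{for every crossing }\gamma\text{ of }R.\tag{4.6}$$

By (4.5), after subtracting constants, a subsequence of $u_n$ converges in $W^{s,2}(R)$. Also
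$$\int_R\big(|g_n|^2+f_n^2+|g_n||\nabla u_n|\big)\le Ce_n\to0.$$
By Proposition 4.3 the limit is constant. Along a further subsequence, $u_n$ converges to this constant in $W^{s,2}$ on almost every horizontal segment of $R$. Since $s>1/2$, the convergence is uniform on such a segment. This contradicts (4.6). ∎

*Proof of Theorem 4.2.* Apply Lemma 4.4 with $U=Q(0,r)$, $\eta=1/2$ and the dyadic $\rho\in[r,2r)$. The moment bounds follow from (4.4) and Proposition 4.6. ∎

## 5. Rigidity of first integrals

We prove Proposition 4.3. The analytic part shows that a nonconstant limit would force $\psi$ to take a common ordered sequence of values along all paths across a rectangle. The stochastic part shows that such a sequence is too sparse.

Call a point $x$ *$r_0$-exposed* for $\psi$ if there is no square $Q$ of side at most $r_0$ that contains $x$ in its interior and satisfies $\min_{\partial Q}\psi>\psi(x)$.

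Given a closed rectangle $R$ and a countable dense family of horizontal and vertical lines (a *grid*), call a path *admissible* if it is a simple polygonal path along grid lines which joins the bottom of $R$ to the top and otherwise lies in the interior of $R$. We also require that it avoid the corners of $R$. Paths are parametrized by arc length.

### 5.1. Analytic part

**Lemma 5.1.** *Let $s\in(\frac12,1)$ and $H'\in(0,1)$ satisfy $s+H'>1$. Let $\psi_n\to\psi$ in $C^{H'}(U)$, and let $(u_n,g_n,f_n)$ be triples for $\psi_n$ satisfying (4.1). Suppose that $u$ is nonconstant on a set of vertical lines of positive measure. Let $\mathcal L$ be any set of vertical lines of full measure.*

*Then there are a rectangle $R\subset U$, a grid, a grid line $\ell\in\mathcal L$ through the interior of $R$, a set $\Theta\subset(0,1)$ of full measure and a function $\Psi:\Theta\to\mathbb R$ with the following properties.*

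**(a)** *For every admissible path $\Gamma$ there is a nondecreasing function $\tau_\Gamma$ on $\Theta$ such that $\psi(\Gamma(\tau_\Gamma(\theta)))=\Psi(\theta)$.*

**(b)** *For $\Gamma=\ell\cap R$, the points $x(\theta)=\Gamma(\tau_\Gamma(\theta))$ satisfy*
$$|\theta-\theta'|\le C_\theta\,|x(\theta)-x(\theta')|^{2s-1}\qquad\text{for all }\theta,\theta'\in\Theta,$$
*where $C_\theta<\infty$ depends on $\theta$.*

**(c)** *For some $r_0>0$, all the points $x(\theta)$ are $r_0$-exposed.*

*Proof.* **Step 1: the grid.** Pass to a subsequence along which $\|u_n-u\|_{W^{s,2}}^2$ and the integrals in (4.1) are summable. By Fubini's theorem, on almost every horizontal or vertical line we have $u_n\to u$ in $W^{s,2}$, hence uniformly, and $g_n\to0$ in $L^2$. Call such lines *good*.

Choose a good line $\ell\in\mathcal L$ on which $u$ is nonconstant, and two good horizontal lines meeting $\ell$ at points where $u$ takes different values. By continuity of $u$ on these lines, and after an affine change of $u$ and the $u_n$, there is a thin rectangle $R$ around $\ell$, with good sides, such that $u<0$ on its bottom and $u>1$ on its top. The same inequalities hold for $u_n$ when $n$ is large. Take a grid of good lines that includes $\ell$.

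**Step 2: level arcs.** By Sard's theorem, almost every $\theta\in(0,1)$ is a regular value of all the $u_n$ and of their restrictions to the sides of $R$. The set $\{u_n=\theta\}$ separates the bottom from the top, so it contains an arc joining the left and right sides. Let $\gamma_n(\theta)$ be the lowest such arc.

If $\theta<\theta'$, the level $\theta$ also separates the bottom from $\gamma_n(\theta')$. Hence $\gamma_n(\theta)$ lies below $\gamma_n(\theta')$. The coarea formula gives
$$\int_0^1d\theta\int_{\gamma_n(\theta)}|g_n|\le\int_R|g_n||\nabla u_n|.$$
The right side is summable, so $\int_{\gamma_n(\theta)}|g_n|\to0$ for almost every $\theta$.

Let $\Gamma$ be an admissible path, or the left side $\Gamma_0$ of $R$. Let $\tau_{\Gamma,n}(\theta)$ be the first time at which it meets $\gamma_n(\theta)$. This is increasing in $\theta$. There are countably many paths, so by Helly's theorem we may assume that $\tau_{\Gamma,n}(\theta)\to\tau_\Gamma(\theta)$ for all $\Gamma$ and almost all $\theta$. Put $x_\Gamma(\theta)=\Gamma(\tau_\Gamma(\theta))$. Then $u(x_\Gamma(\theta))=\theta$.

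**Step 3: Stokes' theorem.** The one-form
$$\omega_n=\psi_n\,du_n+g_{n,1}\,dx_2-g_{n,2}\,dx_1$$
satisfies $d\omega_n=-f_n\,dx_1\wedge dx_2$. Let $J_{\Gamma,n}(\theta)$ be its integral along $\Gamma$ up to time $\tau_{\Gamma,n}(\theta)$.

For admissible $\Gamma$, the initial pieces of $\Gamma$ and $\Gamma_0$, a piece of the bottom and a piece of $\gamma_n(\theta)$ form a Jordan curve. Since $du_n=0$ along $\gamma_n(\theta)$,
$$|J_{\Gamma,n}(\theta)-J_{\Gamma_0,n}(\theta)-c_{\Gamma,n}|\le\int_R|f_n|+\int_{\gamma_n(\theta)}|g_n|\longrightarrow0.\tag{5.1}$$
Here $c_{\Gamma,n}$ is the contribution of the bottom, which does not depend on $\theta$.

**Step 4: Young's estimate.** Let $w_{\Gamma,n}(\tau)$ be $\tau$ plus the sum of $[u_n]^2_{W^{s,2}}$ over the straight pieces of $\Gamma[0,\tau]$. These increasing functions converge uniformly to the continuous function $w_\Gamma$ defined in the same way from $u$.

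On an interval $I$ we have $\operatorname{osc}_Iu_n\le C|I|^{s-1/2}[u_n]_{W^{s,2}(I)}$, and the squared seminorm is superadditive in $I$. So, in the parametrization given by $w_{\Gamma,n}$, the function $u_n$ is $s$-Hölder and $\psi_n$ is $H'$-Hölder, uniformly in $n$.

Young's estimate [Y] says that if $F$ and $G$ are Hölder on $[0,T]$ with exponents $H'$ and $s$, where $H'+s>1$, then
$$\Big|\int_0^TF\,dG-F(0)\big(G(T)-G(0)\big)\Big|\le CT^{H'+s}.$$
Put $W_\Gamma=w_\Gamma\circ\tau_\Gamma$. Since $g_n\to0$ in $L^2$ along $\Gamma$, we get for $\theta<\theta'$
$$\limsup_n\big|J_{\Gamma,n}(\theta')-J_{\Gamma,n}(\theta)-\psi(x_\Gamma(\theta))(\theta'-\theta)\big|\le C_\Gamma\big(W_\Gamma(\theta')-W_\Gamma(\theta)\big)^{s+H'}.$$

The function $W_\Gamma$ is bounded and monotone, hence differentiable almost everywhere. At a point $\theta$ of differentiability, the right side is $o(\theta'-\theta)$ as $\theta'\downarrow\theta$. Comparing $\Gamma$ with $\Gamma_0$ by means of (5.1), we obtain
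$$\psi(x_\Gamma(\theta))=\psi(x_{\Gamma_0}(\theta))=:\Psi(\theta).$$
This holds for all admissible $\Gamma$ and all $\theta$ in a set $\Theta$ of full measure, on which we may assume that every $W_\Gamma$ is differentiable. This proves (a).

For $\Gamma=\ell\cap R$, the same Sobolev inequality gives
$$|\theta-\theta'|^2\le C|x(\theta)-x(\theta')|^{2s-1}|W_\Gamma(\theta)-W_\Gamma(\theta')|\le C_\theta|x(\theta)-x(\theta')|^{2s-1}|\theta-\theta'|,$$
which is (b).

**Step 5: exposure.** The points $x(\theta)$ stay at positive distance from $\partial R$, because $u$ is continuous on $\ell$. Take $r_0$ less than half this distance.

Suppose that $x(\theta)$ is not $r_0$-exposed. By continuity of $\psi$, it is an interior point of a rectangle $Q$ inside $R$, with sides on the grid, such that $\min_{\partial Q}\psi>\Psi(\theta)$. For large $n$ the arc $\gamma_n(\theta)$ first meets $\ell$ inside $Q$. So it meets $\partial Q$, and it does not meet $\ell$ below $Q$.

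Consider the two admissible paths that follow $\ell$ but go around $Q$, one on the left and one on the right. For one of them, the first meeting with $\gamma_n(\theta)$ is on $\partial Q$ for infinitely many $n$. Then (a) gives $\Psi(\theta)\in\psi(\partial Q)$, a contradiction. ∎

### 5.2. Stochastic part

Say that $\psi$ has a *ring of radius $r$ around $z$* if $\psi\ge\psi(z)+r^H$ on $\partial Q(z,r)$. The next lemma holds for every $H\in(0,1)$.

**Lemma 5.2.** *There is $c_1\in(0,1-H)$ with the following property. Let $0<10r_-\le r_1\le r_2\le r_+$, and let $\phi$ be deterministic with $|\nabla\phi|\le r_2^{H-1}$ on $Q(z,r_2)$. Let $\mathcal N$ be the event that $\psi=\psi_{r_-,r_+}+\phi$ has no ring around $z$ with radius in $[r_1,r_2]$. Then, for every interval $I$,*
$$\mathbb P\big(\mathcal N,\ \psi(z)\in I\big)\le C(r_1/r_2)^{c_1}\,\mathbb P(\psi(z)\in I)+C(r_1/r_2)^2.$$
*If $I=\mathbb R$, we may take $r_+=\infty$.*

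*Proof.* Write $\psi=\psi'+\psi''$, where $\psi'$ consists of $\phi$ and the contribution of the noise in the cone $\{|y-z|\le2\sigma\}$. Then $\psi'$ and $\psi''$ are independent, and $\psi''(z)=0$.

Consider the $n$ radii $8^i\in[r_1,r_2]$, and put
$$D_i=8^{-iH}\max_{\partial Q(z,8^i)}|\psi'-\psi'(z)|.$$
Decompose $\psi'$ into layers $8^{l-1}<\sigma\le8^l$. We bound the layers with $l\le i$ by their supremum and the others by their gradient. By (P2),
$$D_i\le C+\sum_l8^{-|i-l|\min(H,1-H)}Y_l,$$
where the $Y_l\ge0$ are independent and have uniformly Gaussian tails. Therefore $\mathbb E\exp(\sum_iD_i)\le e^{Cn}$. For a large constant $L$, outside an event of probability $8^{-2n}$, at least $n/2$ of the $D_i$ are at most $L$.

On $\partial Q(z,r)$, the field $\psi''$ depends only on the noise with $\frac23r\le|y-z|\le2\sqrt2\,r$. Its restrictions to our $n$ squares are therefore independent. Moreover,
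$$\mathbb P\big(\psi''\ge(L+1)r^H\text{ on }\partial Q(z,r)\big)\ge p_0>0,$$
with $p_0$ independent of $r$. Indeed, $|\psi''|\le Cr^H$ there with probability at least $1/2$. We can then raise $\psi''$ by a large multiple of $r^H$, at bounded Cameron–Martin cost, by shifting the noise on the set
$$\{r/10<\sigma\le r/5,\ \operatorname{dist}(y,\partial Q(z,r))\le r/5\},$$
which lies outside the cone.

So, outside the exceptional event, the conditional probability of $\mathcal N$ given $\psi'$ is at most $(1-p_0)^{n/2}$. Since $\psi(z)$ is determined by $\psi'$, the lemma follows. ∎

For the rest of this section, $H<1/2$ and $\psi=\psi_{0,1}+\phi$, with $\phi$ deterministic and Lipschitz. An *upcrossing* of $[a,a']$ is a passage from a value at most $a$ to a value at least $a'$.

**Lemma 5.3.** *Let $R'$ be a closed rectangle and $\eta>0$. Let $N(a,\delta)$ be the least number of upcrossings of $[a,a+\delta]$ made by $\psi$ along a path in $R'$ from the bottom to the top. Almost surely, for all sufficiently small dyadic $\delta$,*
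$$\sum_{a\in\delta\mathbb Z}N(a,\delta)\le\delta^{-1-3\eta}.$$

*Proof.* **Step 1: reduction to counting components.** Let $Z=\{\psi\ge a+\delta\}\cap R'$. Let $\mathcal C_1,\dots,\mathcal C_K$ be those components of $\{\psi>a\}\cap R'$ which contain a connected subset of $Z$ joining the left and right sides. We claim that $N(a,\delta)\le K$.

The compact set $Z\setminus\bigcup_i\mathcal C_i$ has no component joining the left and right sides. So some path from the bottom to the top avoids it. Take the first of the compact sets $Z\cap\mathcal C_i$ that this path visits. Replace the piece between the first and last visits to that set by a path inside $\mathcal C_i$, and continue in the same way along the rest of the path. The resulting path makes at most one upcrossing for each $i$. This proves the claim.

Place *seeds* on the left side of $R'$ at spacing $\delta^{2/H}$. By the Hölder continuity of $\psi$, almost surely for small $\delta$, and for all $a$, each $\mathcal C_i$ contains a seed.

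**Step 2: sprinkling.** Divide $R'$ into $J=\lceil\log^2(1/\delta)\rceil$ equal vertical slabs, and let $R_j$ be the union of the first $j$. Let $K_j(\psi)$ count the components of $\{\psi>a\}\cap R_j$ that contain a seed and touch the right side of $R_j$. Then $K_j\le C\delta^{-2/H}$ always, and $K\le K_J$ for small $\delta$.

Put $\rho=\delta^\eta$. Let $\varphi\ge0$ be smooth and compactly supported, zero on $R_j$, equal to $\rho^{H/2}$ on the right side of $R_{j+1}$, and such that $\|\varphi\|_{W^{2,2}}\le CJ^2\rho^{H/2}$. Divide the right side of $R_{j+1}$ into $O(1/\rho)$ intervals of length at most $\rho$. By (P2), except with probability smaller than any power of $\delta$, the oscillation of $\psi$ on each of them is less than $\rho^{H/2}$. On this event,
$$K_{j+1}(\psi+\varphi)\le K_j(\psi)-K_{j+1}(\psi)+C/\rho.\tag{5.2}$$

To see this, consider the $K_j(\psi)$ components counted in $R_j$, which are unaffected by $\varphi$. At least $K_{j+1}(\psi)$ of them are connected within $\{\psi>a\}\cap R_{j+1}$ to the right side of $R_{j+1}$. Every interval that meets $\{\psi>a\}$ lies entirely in $\{\psi+\varphi>a\}$. So after adding $\varphi$, these components belong to at most $C/\rho$ components in $R_{j+1}$. Finally, every component counted by $K_{j+1}(\psi+\varphi)$ contains one of the $K_j(\psi)$ original components. This gives (5.2).

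The spectral density of $\psi_{0,1}$ at frequency $p$ is a multiple of $\int_0^1\sigma^{2H+1}|\hat k(\sigma p)|^2d\sigma$, which is at least $c(1+|p|)^{-2-2H}$. So the Cameron–Martin norm of $\varphi$ is at most $CJ^2\rho^{H/2}$. The density of the shifted law is therefore at least $9/10$, except with probability smaller than any power of $\delta$. Hence, for small $\delta$,
$$\mathbb EK_{j+1}(\psi+\varphi)\ge\tfrac9{10}\,\mathbb EK_{j+1}(\psi)-1.$$
Together with (5.2), this yields
$$\mathbb EK_{j+1}\le\tfrac35\,\mathbb EK_j+C/\rho.$$
Iterating gives $\mathbb EK_J\le C\delta^{-\eta}$, uniformly in $a$.

Now sum over $a\in\delta\mathbb Z$ with $|a|\le\delta^{-\eta}$, and apply Markov's inequality and the Borel–Cantelli lemma. The other levels do not contribute for small $\delta$, because $\psi$ is bounded on $R'$. ∎

The level sets of $\psi$ on a line have dimension $1-H$. The last lemma shows that exposed points give a strictly smaller dimension, even when the level is allowed to vary.

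**Lemma 5.4.** *Fix a vertical line $\ell$, and put $\alpha_0=1-H-c_1/2$. Almost surely the following holds for every $r_0>0$. If $A\subset\ell$ is a bounded set of $r_0$-exposed points and $\psi|_A$ is $\frac12$-Hölder, then, along a sequence $r\to0$, the set $A$ can be covered by $O(r^{-\alpha_0})$ intervals of length $r$.*

*Proof.* Fix a bounded segment of $\ell$ and an integer $m>4/c_1$. Fix $\alpha>0$ with $H(1+m\alpha)<1/2$, and let $\eta>0$ be very small compared with $\alpha$. For small $r$, put
$$\Lambda=\lceil r^{-\alpha}\rceil,\qquad M=r^{-\eta},\qquad\rho_j=\Lambda^{-j}r,\qquad\psi^j=\psi_{\rho_j,1}+\phi\qquad(0\le j\le m).$$
By (P2), except with probability smaller than any power of $r$, we have on a neighbourhood of the segment
$$|\psi|\le M,\qquad|\psi-\psi^j|\le M\rho_j^H,\qquad|\nabla\psi^j|\le M\rho_j^{H-1}\qquad(0\le j\le m).\tag{5.3}$$

Fix an interval $I$ of length $r$ and a level $a$. Divide $I$ repeatedly into $\Lambda$ equal parts, and declare $I$ *alive*. An interval of generation $j\ge1$, with centre $z$, is *alive* if its parent is alive and the following three conditions hold:

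1. $|\nabla\psi^{j-1}|\le M\rho_{j-1}^{H-1}$ on $Q(z,\rho_{j-1})$;
2. $|\psi^j(z)-a|\le4M\rho_j^H$;
3. $\psi^j$ has no ring around $z$ with radius in $[(5M)^{1/H}\rho_j,\ M^{-2}\rho_{j-1}]$.

Suppose that (5.3) holds and $r$ is small compared with $r_0$. Let $x\in I$ be $r_0$-exposed, with $|\psi(x)-a|\le2\rho_m^H$. Then all intervals containing $x$ are alive. Conditions 1 and 2 are immediate. A ring as in condition 3 would give $\psi\ge\psi^j(z)+4M\rho_j^H$ on its boundary, whereas $\psi(x)\le\psi^j(z)+2M\rho_j^H$.

Let $N_j$ be the number of alive intervals of generation $j$. Condition on the noise at scales above $\rho_{j-1}$. The variance of $\psi_{\rho_j,\rho_{j-1}}(z)$ is of order $\rho_{j-1}^{2H}$. So by Lemma 5.2, each child of an alive interval is alive with probability at most $M^C\Lambda^{-H-c_1}$.

Families whose parents are more than $10\rho_{j-1}$ apart are conditionally independent, and each family has $\Lambda$ members. Splitting the parents into boundedly many classes and applying Chernoff's bound, we obtain
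$$N_j\le C\max\big(M^C\Lambda^{1-H-c_1}N_{j-1},\ M\Lambda\big),$$
except with probability $Ce^{-cM}$. Since $m>4/c_1$ and $\eta$ is small, it follows for small $r$ that
$$N_m\le M^{C_m}\Lambda^{1+m(1-H-c_1)}\le(r/\rho_m)^{\alpha_0}.\tag{5.4}$$

Now let $r$ run through the decreasing sequence in which each term is the value of $\rho_m$ for the preceding one. Use the corresponding nested partitions of the segment. By the Borel–Cantelli lemma, almost surely for all small $r$ in the sequence, (5.3) holds, and (5.4) holds for every $I$ in the partition and every $a\in\rho_m^H\mathbb Z$ with $|a|\le2M$.

On $A\cap I$, the oscillation of $\psi$ is $O(r^{1/2})$, which is at most $\rho_m^H$ for small $r$. So one level $a$ serves for all of $A\cap I$, and this set is covered by $(r/\rho_m)^{\alpha_0}$ intervals of length $\rho_m$. Multiplying these bounds along the sequence proves the lemma. ∎

### 5.3. Proof of Proposition 4.3

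As $s\uparrow1-H/2$, we have $2s-1\to1-H$. Since $H<1/2$, we can fix $s<1-H/2$ and then $p>1$ such that
$$s+H>1,\qquad2s-1>\alpha_0,\qquad\frac{2s-1}p\ge\frac12.$$
Fix $\eta>0$ with $1+3\eta<p$.

Almost surely, the conclusion of Lemma 5.3 holds for all rational rectangles. By Fubini's theorem, the conclusion of Lemma 5.4 almost surely holds for a set $\mathcal L$ of vertical lines of full measure. The same is true after rotating the plane by a right angle. Fix such an outcome.

Suppose that $u$ is not constant. After a rotation if necessary, it is nonconstant on a set of vertical lines of positive measure, so Lemma 5.1 applies.

We first show that $\Psi$ has finite $p$-variation. Choose a rational rectangle $R'$ that is strictly narrower and taller than $R$ and crosses it. Given $a$ and $\delta$, take a path realizing $N(a,\delta)$. Approximate it by a grid path, erase loops, and extract a piece crossing $R$. This gives an admissible path along which $\psi$ makes at most $N(a,\delta)$ upcrossings of $[a-\delta,a+2\delta]$. By Lemma 5.1(a), the same bound holds for $\Psi$.

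Every increment of $\Psi$ of size at least $4\delta$ crosses such an interval with $a\in\delta\mathbb Z$. Between two downcrossings of an interval there is an upcrossing. So by Lemma 5.3, the number of non-overlapping increments of size at least $4\delta$ is $O(\delta^{-1-3\eta})$. Summing over dyadic $\delta$ shows that the $p$-variation is finite.

The $p$-th power of the $p$-variation of $\Psi$ on $\Theta\cap[0,\theta]$ is a bounded monotone function of $\theta$, hence differentiable almost everywhere. Combining this with Lemma 5.1(b), we find a set $\Theta'\subset\Theta$ of positive measure and a constant $C$ such that
$$|\Psi(\theta)-\Psi(\theta')|^p\le C|\theta-\theta'|\le C^2|x(\theta)-x(\theta')|^{2s-1}\qquad(\theta,\theta'\in\Theta').\tag{5.5}$$

Thus $\psi$ is $\frac12$-Hölder on $A=x(\Theta')$, and the points of $A$ are exposed by Lemma 5.1(c). By Lemma 5.4, $A$ is covered by $O(r^{-\alpha_0})$ intervals of length $r$, along a sequence $r\to0$. By (5.5), each interval corresponds to a set of parameters $\theta$ of diameter $O(r^{2s-1})$. Hence
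$$|\Theta'|=O(r^{2s-1-\alpha_0})\to0,$$
a contradiction. ∎

## 6. The planar diffusion and its properties

### 6.1. The case $H<1/2$: proof of Theorem 1.2

**The resolvent equation.** For $\lambda\in(0,1]$, put $L=\lambda^{-\zeta}$ and
$$\chi(x)=\int_0^\infty e^{-\lambda t}E_x[V_1(X_t)]\,dt,\qquad u(x)=x_1+\chi(x).$$
The field $\chi$ is stationary, centred, and has all moments. It solves $\lambda\chi-\mathscr G\chi=V_1$, so it is smooth by elliptic regularity, and $\mathscr Gu=\lambda\chi$. Define
$$A=\mathbb E|\nabla u(0)|^2,\qquad D=A+\lambda\|\chi(0)\|_2^2.$$
Testing the equation against $\chi$ and using $\operatorname{div}V=0$ gives the usual energy identity
$$D=1+\mathbb E[V_1(0)\chi(0)].$$
Apply Theorem 4.2 to the triple $(u,-\nabla u,\lambda\chi)$. By stationarity and Hölder's inequality,
$$\sup_{|h|\le r}\|u(h)-u(0)\|_{3/2}\le Cr^{1-H/2}A^{1/2}+Cr^{2-H}\lambda\|\chi(0)\|_2\qquad(r>0).\tag{6.1}$$
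For $r\le L$ the right side is at most $Cr^{1-H/2}D^{1/2}$.

**Upper bound.** Let $\Phi$ be an even smooth probability density supported in $B_1$, and put $\Phi_r=r^{-2}\Phi(\cdot/r)$. By (P2), $\|\Phi_r*V_1\|_3\le Cr^{H-1}$, where fields are evaluated at $0$. Stationarity and telescoping give
$$\mathbb E[V_1\chi]=\mathbb E[(\Phi_L*V_1)(\Phi_L*\chi)]+\sum_{r=2^{-j}L,\ j\ge0}\mathbb E\big[\big((\Phi_{r/2}+\Phi_r)*V_1\big)\big((\Phi_{r/2}-\Phi_r)*u\big)\big].$$
We replaced $\chi$ by $u$ in the sum because $\Phi_{r/2}-\Phi_r$ annihilates affine functions.

The first term is at most $CL^{H-1}(D/\lambda)^{1/2}=CL^{H/2}D^{1/2}$. By (6.1), the term of index $r$ is at most $Cr^{H/2}D^{1/2}$. Therefore $D\le1+CL^{H/2}D^{1/2}$, and so
$$D\le CL^H.\tag{6.2}$$

Itô's formula gives
$$X_t^1=\chi(0)-\chi(X_t)+\lambda\int_0^t\chi(X_\tau)\,d\tau+\sqrt2\int_0^t\nabla u(X_\tau)\cdot dB_\tau.$$
With $\lambda=1/t$, this yields $\mathbb E|X_t^1|^2\le CtD\le Ct^{2\zeta}$. By isotropy and (2.2), we conclude that $\mathbb E[S_t^2]\le Ct^{2\zeta}$.

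**Lower bound on the variance.** We have $\mathbb E[u(re_1)-u(0)]=r$. By (6.2), $\lambda\|\chi(0)\|_2\le CL^{H-1}$. So (6.1) gives
$$r\le Cr^{1-H/2}A^{1/2}+Cr\,(r/L)^{1-H}.$$
Choosing $r$ to be a small fixed multiple of $L$, we obtain $A\ge cL^H$.

Let $m_t(x)=E_x[X_t^1]$ and $v(t)=\mathbb E[\operatorname{Var}(X_t^1\mid V)]$. Itô's formula for the martingale $m_{t-\tau}(X_\tau)$, together with stationarity, gives
$$v(t)=2\int_0^t\mathbb E|\nabla m_\tau(0)|^2\,d\tau.$$
In particular, $v$ is increasing and $v(t)\ge2t$. Since $u=\lambda\int_0^\infty e^{-\lambda\tau}m_\tau\,d\tau$, Jensen's inequality and the upper bound on $v$ show that, for $M\ge1$,
$$cL^H\le A\le\frac{\lambda^2}2\int_0^\infty e^{-\lambda\tau}v(\tau)\,d\tau\le\frac\lambda2\,v(M/\lambda)+CL^H\int_M^\infty e^{-y}y^{2\zeta}\,dy.$$
Fix $M$ large. Then $v(M/\lambda)\ge cL^2$, which gives $v(t)\ge ct^{2\zeta}$ for $t\ge M$. For $1\le t\le M$ we use $v(t)\ge2t$.

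**Confinement is unlikely.** Take $\lambda=1/t$, $r=\delta L$ and $R=\sqrt\delta\,L$. Let $0\le\varphi\le1$ be smooth, equal to $1$ on $B_{2r}$ and supported in $B_{3r}$. Put
$$w(x)=\lambda\int_0^\infty e^{-\lambda\tau}E_x[\varphi(X_\tau)]\,d\tau.$$
Then $0\le w\le1$ and $\mathscr Gw=\lambda(w-\varphi)$. Invariance of Lebesgue measure and the energy estimate give
$$\int w\le Cr^2,\qquad\int|\nabla w|^2\le C\lambda r^2.$$
So the triple associated with $w$ has $\mathcal E_R(\mathbb R^2)\le C\lambda r^2$.

Compare $w(x)$ with the average of $w(x+h)$ over $h\in B_R$. Theorem 4.2 gives
$$\frac1{|B_r|}\int_{B_r}w\le C\frac{r^2}{R^2}+C\big(\mathcal K_R\,\lambda R^{2-H}\big)^{1/2}.$$
For $x\in B_r$, the value $w(x)$ is at least $1-e^{-1}$ times the probability that the particle started at $x$ stays within distance $r$ of $x$ up to time $t$. Taking expectations and using stationarity,
$$\mathbb P(S_t\le\delta t^\zeta)\le C\delta+C\delta^{(2-H)/4}\le C\delta^{1/3}.$$
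This completes the proof of Theorem 1.2. ∎

### 6.2. The case $H>2/3$: proof of Theorem 1.3

Let $F=\psi_{1,\infty}-\psi_{1,\infty}(0)$. Since $\nabla^\perp F\cdot\nabla F=0$, we have
$$\mathscr GF=\operatorname{div}G,\qquad G=\nabla F-\psi_{\varepsilon,1}\nabla^\perp F.$$
The field $G$ is stationary, and $\|G(0)\|_2\le C$ by (P2). Itô's formula and (2.1) give
$$\mathbb E\sup_{t'\le t}F(X_{t'})^2\le Ct.\tag{6.3}$$

For large $M$, put $r_1=10M^{1/2}t^{1/(2H)}$ and $r_2=\frac12Mt^{1/(2H)}$. By Lemma 5.2, except with probability $CM^{-c}$, the field $F$ has a ring around $0$ with radius in $[r_1,r_2]$. If in addition $S_t\ge Mt^{1/(2H)}$, the path meets this ring, and so $\sup_{t'\le t}F(X_{t'})\ge r_1^H$. By (6.3), this has probability at most $CM^{-H}$. This proves the first bound.

Since $H>2/3$, we can fix $\zeta'$ with $\frac1{2H}<\zeta'<\zeta$. The first bound gives $\mathbb P(S_t>t^{\zeta'})\le Ct^{-c'}$ for some $c'>0$. Fix $p\in(2-H,2)$. Theorem 1.1 and Hölder's inequality yield
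$$c\,t^{p\zeta}\le\mathbb E[S_t^p]\le t^{p\zeta'}+\big(\mathbb E[S_t^2]\big)^{p/2}\big(Ct^{-c'}\big)^{1-p/2}.$$
Hence, for large $t$,
$$\mathbb E[S_t^2]\ge c\,t^{2\zeta+\delta},\qquad\delta=c'\Big(\frac2p-1\Big).$$
For bounded $t$ this follows from Theorem 1.1. The statement about $\mathbb E|X_t|^2$ now follows from (2.2). ∎
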